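\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Reg}{\operatorname{Reg}}

\begin{document}

\title[Lower bounds for singular Navier-Stokes solutions]{Single exponential lower bounds for singular Navier-Stokes solutions and a double logarithmic blow-up rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barker obtained quantitative lower bounds for singular solutions of the 3D Navier-Stokes equations whose data are approximately axisymmetric and decay vertically. His bounds are exponentially small just after a blow-up time and doubly exponentially small at later times.

We prove a single exponential lower bound at all positive times, with no assumption of symmetry or decay. A bound on the initial energy suffices, as does a bound in $\dot B^{-1+3/p}_{p,\infty}$. The proof replaces annuli of regularity by half-balls of regularity, which can be located at polynomial cost.

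As applications, we improve Tao's triple logarithmic blow-up rate for the $L^3$ norm to a double logarithmic rate, and obtain the same rate in all non-endpoint critical Besov spaces. We also prove Tao's conjecture on the blow-up of a slightly supercritical Orlicz norm, with one logarithm fewer than conjectured.
\end{abstract}

\maketitle

\section{Introduction}
We study the Navier-Stokes equations in $\R^3\times(0,\infty)$,
\begin{equation}\label{NSE}
\partial_tv-\Delta v+v\cdot\nabla v+\nabla\pi=0,\qquad \operatorname{div}v=0,\qquad v(\cdot,0)=v_0.
\end{equation}
Leray \cite{Le} showed that the $L^p$ norms with $p>3$ diverge at a first blow-up time $T^*$. Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS} proved that the critical $L^3$ norm is unbounded as well; see \cite{Se12,GKP,Al18} for extensions. Their proof rests on backward uniqueness, which prevents a singular solution from vanishing at time $T^*$. Tao \cite{Tao} made the argument quantitative and obtained
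\begin{equation}\label{taorate}
\limsup_{t\uparrow T^*}\frac{\|v(t)\|_{L^3}}{(\log\log\log\frac1{T^*-t})^c}=\infty .
\end{equation}

How small can a singular solution be at a prescribed time? For $\|v_0\|_{L^3}\le M$, Barker and Prange \cite{BP21} bounded $v(T^*)$ from below by a quantity of size $\exp(-\exp\exp M^C)$. Barker \cite{Ba} noted that one exponential can be removed in general. He then considered approximately axisymmetric data with
\begin{equation}\label{barkerhyp}
\|v_0\|_{L^3}+\big\||x_3|^{1-\frac3r}v_0\big\|_{L^r}\le M\quad\text{for some }r\in(3,\infty].
\end{equation}
For such data his Theorem 1 gives, with $\lambda_0=1/128000000$,
\begin{equation}\label{barker1}
\int_{M^{c_0}\sqrt T<|y|<M^{c_1}\sqrt T}|v(y,T)|\,dy\ge Te^{-M^{c_2}},\qquad T\in[T^*,(1+\lambda_0)T^*].
\end{equation}
If the $H^1$ norm of $v_0$ is added to the left side of \eqref{barkerhyp}, his Theorem 2 gives
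\begin{equation}\label{barker2}
\int_{M^{c_3}<|y|<\exp(M^{c_4})}|v(y,T)|\,dy\ge \exp(-\exp M^{c_5}),\qquad T\in[M^{-5},M^5].
\end{equation}
Here we prove \eqref{barker1} for general data and at all times. This removes an exponential from \eqref{barker2} and a logarithm from \eqref{taorate}.

\subsection{Main results}
Fix $p\in(3,\infty)$. For $1\le q\le\infty$ and a length $\ell>0$, set
\[
N_q(u;\ell):=\inf\Big\{\ell^{-\frac12}\|f\|_{L^2}+\|g\|_{\dot B^{-1+3/p}_{p,q}}:\ u=f+g\Big\}.
\]
This quantity is nonincreasing in $q$ and in $\ell$. It is at most $\ell^{-1/2}\|u\|_{L^2}$. Moreover $N_3(u;\ell)\le C\|u\|_{L^3}$ and $N_\infty(u;\ell)\le C\|u\|_{L^{3,\infty}}$.

In all statements, $v$ is a suitable Leray-Hopf solution of \eqref{NSE} and $M\ge2$. Definitions are in Section \ref{notation}.

\begin{theorem}\label{thm1}
There is $C=C(p)$ with the following property. Suppose that $(x_0,T^*)$ is a singular point of $v$ and that $N_\infty(v_0;\sqrt{T^*})\le M$. For any $T>0$, put $\Lambda:=M\max\{T/T^*,T^*/T\}$. Then
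\begin{equation}\label{main}
\int_{\Lambda\sqrt T<|y-x_0|<\Lambda^C\sqrt T}|v(y,T)|\,dy\ge Te^{-\Lambda^C}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
There is a universal constant $C$ such that the following hold whenever $(x_0,T^*)$ is a singular point of $v$.
\begin{enumerate}
\item[(i)] If $\|v_0\|_{H^1}\le M$, then
\[
\int_{M<|y-x_0|<M^C}|v(y,T)|\,dy\ge e^{-M^C}\qquad\text{for all }T\in[M^{-5},M^5].
\]
\item[(ii)] If $\|v_0\|_{L^2}\le M(T^*)^{1/4}$, then
\[
\|v(T)\|_{L^2}\ge\|v_0\|_{L^2}\exp\Big(-M^C\,\frac T{T^*}\Big)\qquad\text{for all }T\ge T^*.
\]
\end{enumerate}
\end{theorem}

Applying Theorem \ref{thm1} at many scales gives bounds on critical norms.

\begin{theorem}\label{thm3}
Let $1\le q<\infty$ and let $X$ be $L^3$ or $\dot B^{-1+3/p}_{p,q}$. There are $C,c>0$, depending only on $p$ and $q$, such that the following hold.
\begin{enumerate}
\item[(i)] If $v$ is smooth on $(0,T]$ and $\|v(t)\|_X\le M$ for $0<t\le T$, then
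\[
\|v(T)\|_{L^\infty}\le T^{-\frac12}\exp\exp(M^C).
\]
\item[(ii)] Let $T^*$ be the first blow-up time. At most $\exp(M^C)$ of the intervals
\[
I_j:=\big((1-2^{-j})T^*,(1-2^{-j-1})T^*\big],\qquad j\ge0,
\]
contain a time $t$ with $N_q(v(t);\sqrt{T^*-t})\le M$. Consequently,
\begin{equation}\label{rate}
\limsup_{t\uparrow T^*}\frac{\|v(t)\|_X}{(\log\log\frac1{T^*-t})^c}=\infty .
\end{equation}
\item[(iii)] There is a universal $c_*>0$ such that, if $T^*$ is the first blow-up time,
\[
\limsup_{t\uparrow T^*}\int_{\R^3}\frac{|v(x,t)|^3}{\big(\log\log(e^e+|v(x,t)|)\big)^{c_*}}\,dx=\infty .
\]
\end{enumerate}
\end{theorem}

Part (ii) says more than \eqref{rate}. For large $J$, a double logarithmic lower bound holds throughout all but $\sqrt J$ of the first $J$ intervals $I_j$.

Our last result concerns both sides of $T^*$.

\begin{theorem}\label{thm4}
Let $T^*$ be the first blow-up time and let $0<|s|\le T^*/8$. Suppose that $N_\infty(v(t);\sqrt{T^*-t})\le M$ for $0<t\le T^*-|s|$. Then, with $C=C(p)$ and for $1\le r\le\infty$,
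\[
\|v(T^*+s)\|_{L^r}\ge e^{-M^C}|s|^{-\frac12(1-\frac3r)},\qquad
\|v(T^*+s)\|_{L^3}^3\ge e^{-M^C}\log\frac{T^*}{|s|}.
\]
\end{theorem}

\subsection{Comparison with previous literature and strategy}
\subsubsection{Lower bounds at and beyond a blow-up time}
Under the hypotheses of \cite{Ba}, Section 2 of that paper shows that $|x_0|\le M^{C}\sqrt{T^*}$. After replacing $M$ by a power of itself, the annulus in \eqref{main} therefore lies in a comparable annulus centered at the origin. So Theorem \ref{thm1} contains \eqref{barker1}, up to the values of the exponents, and Theorem \ref{thm2}(i) improves both the radius and the bound in \eqref{barker2}. For Besov data, a non-quantitative lower bound at time $T^*$ is due to Albritton and Barker \cite{AB}.

The general scheme comes from \cite{Tao}, in the physical space form of \cite{BP21}. A singularity forces the vorticity to concentrate at earlier times. Unique continuation, during an epoch of regularity, carries this information into a region where $v$ stays regular. Backward uniqueness then carries it to time $T$.

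In those works the region is an annulus around the singular point whose radii have ratio $M^C$. Finding it by pigeonholing costs an exponential. In \cite{Ba} the symmetry and decay of the data supply the annulus.

Our main new idea is to change the base point. Call a point \emph{active} if $v$ is not small there. Only polynomially many unit balls contain active points. Start from the singular point and fix a direction. Whenever the large half-ball lying ahead contains an active point, jump to that point. The process ends after polynomially many jumps, at an active point with a half-ball of regularity in front of it. This point need not be singular, but activity is enough to force vorticity concentration near it. A Carleman inequality in a ball tangent to the flat side of the half-ball completes the argument.

The threshold for activity may be any small power of $\Lambda^{-1}$. The vorticity equation then has small coefficients on the whole relevant time interval. One application of the Carleman inequality suffices, and we avoid the iteration in time that produces the second exponential in \eqref{barker2}.

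\subsubsection{Critical norms and blow-up from the right}
To our knowledge, \eqref{taorate} was the best rate known for the $L^3$ norm of a general solution. Double logarithmic rates were stated by Palasek \cite{Pa} for axisymmetric solutions and for norms weighted by the distance to an axis; see also the discussion of that proof in \cite[Section 1.3]{Ba}. In Besov spaces, Hu, Nguyen, Nguyen and Zhang \cite{HNNZ} obtained a triple exponential bound under joint control of the $\dot B^{-1+3/p}_{p,\infty}$ norm and of $\||D|^{-1+3/p}v\|_{L^p}$.

Tao \cite{Tao} conjectured Theorem \ref{thm3}(iii) with three logarithms. Barker and Prange \cite{BPmild} proved it with four, and Barker and Popkin \cite{BPo} localized their result. Blow-up from the right was first obtained in \cite[Theorem 3]{Ba}, under pointwise bounds on $|x||v(x,t)|$. Theorem \ref{thm4} needs only a Besov bound.

Our lower bounds at different scales need not live in disjoint regions of space, so we add them in frequency. A related summation with mean-zero test functions appears in \cite{HNNZ}.

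\subsection{Remarks}
\subsubsection{Solutions that are not singular}
In Theorems \ref{thm1} and \ref{thm2}(ii), the singularity can be replaced by the assumption
\begin{equation}\label{alt}
v(\cdot,T^*)\text{ is continuous at }x_0\quad\text{and}\quad |v(x_0,T^*)|\ge M^{-1}(T^*)^{-\frac12}.
\end{equation}
The proofs below cover both cases.

\subsubsection{Optimality}
Proposition \ref{sharp} gives a nonzero smooth solution with $\|v(t)\|_{L^2}\le e^{-t}$. Thus, under \eqref{alt}, the linear dependence on $T/T^*$ in the exponent of Theorem \ref{thm2}(ii) is optimal, and $e^{-\Lambda^C}$ in \eqref{main} cannot be replaced by a power of $\Lambda$. The example is regular, so it does not settle optimality among singular solutions.

We have not decided whether a lower bound polynomial in $M$ holds for global norms of $v(T)$ when $T$ is comparable to $T^*$. Nor do we know whether \eqref{rate} holds with a single logarithm. The exponents $C$ are effective, but we do not compute them.

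\subsection{Notation}\label{notation}
We write $\omega=\nabla\times v$, $B(r)=B(0,r)$ and $Q((x,t),r)=B(x,r)\times(t-r^2,t)$. The Leray projector is $\mathbb P$ and the Riesz transforms are $\mathcal R_i$. The blocks $\dot\Delta_j$ and the Besov spaces are those of \cite[Chapter 2]{BCD}. We fix a radial $0\le\zeta\in C_c^\infty(B(1))$ of integral one and put $\zeta_\rho=\rho^{-3}\zeta(\cdot/\rho)$.

Constants $C$, $c$ and $O(1)$ depend only on $p$, and in Section \ref{sec6} also on $q$. The Besov spaces increase with $p$, so we assume from now on that $p\ge4$.

A \emph{suitable Leray-Hopf solution} is a distributional solution
\[
v\in C_w([0,\infty);L^2_\sigma)\cap L^2(0,\infty;\dot H^1),\qquad \pi=\mathcal R_i\mathcal R_j(v_iv_j),
\]
that satisfies the global energy inequality from time $0$ and the local energy inequality of \cite{CKN}. Let $\varphi=\varphi(x)\ge0$ be smooth and bounded, with bounded derivatives. A cut-off argument gives, for almost every $s$ and all $t>s$,
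\begin{equation}\label{LEI}
\int\varphi|v(t)|^2+2\int_s^t\!\!\int\varphi|\nabla v|^2\le\int\varphi|v(s)|^2+\int_s^t\!\!\int\big(|v|^2\Delta\varphi+(|v|^2+2\pi)v\cdot\nabla\varphi\big).
\end{equation}

A point $(x,t)$ is \emph{singular} if $v$ is unbounded in $Q((x,t),r)$ for all small $r$. We call $v$ \emph{smooth} on a time interval if it is bounded on $\R^3\times I$ for each compact subinterval $I$. We call $T^*$ the \emph{first blow-up time} if $v$ is smooth on $(0,T^*)$ and has a singular point at time $T^*$. For $t$ in an open interval of smoothness, $v(\cdot,t+\cdot)$ is again a suitable Leray-Hopf solution.

\section{Quantitative half-balls of regularity}\label{sec2}
Let $\Psi(s):=\min\{s^{10/3},s^p\}$. The data enter the proof only through the next lemma. It uses Calder\'on's splitting \cite{Ca}, adapted to Besov spaces as in \cite{Al18,AB}.

\begin{lemma}\label{apriori}
If $N_\infty(v_0;1)\le M$ and $0<\tau\le1$, then
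\[
\int_{\tau/2}^1\int_{\R^3}\Psi(|v|)\,dxdt\le(M/\tau)^C.
\]
\end{lemma}

\begin{proof}
Write $v_0=f+g$ with $\|f\|_{L^2}+\|g\|_{\dot B^{-1+3/p}_{p,\infty}}\le2M$. Put $g_0=\sum_{j\le0}\dot\Delta_jg$, and $g_j=\dot\Delta_jg$ for $j\ge1$. Then $\|g_j\|_{L^p}\le CM2^{j(1-3/p)}$ for $j\ge0$. Choose smooth Fourier cut-offs $P_j$ with $P_jg_j=g_j$, supported in a ball for $j=0$ and in dyadic annuli for $j\ge1$.

Fix $\alpha\in(\frac{p-3}{p-2},1)$ and a small $\varepsilon=\varepsilon(p)$. Set
\[
h_j=\varepsilon^2M^{-1}2^{\alpha j},\qquad g_j^+=g_j1_{\{|g_j|>h_j\}},\qquad g_j^-=g_j-g_j^+.
\]
Then $\|g_j^+\|_{L^2}^2\le h_j^{2-p}\|g_j\|_{L^p}^p\le C_\varepsilon M^{2p-2}2^{-cj}$. Hence
\[
u_0:=\mathbb Pf+\sum_j\mathbb PP_jg_j^+\quad\text{satisfies}\quad\|u_0\|_{L^2}\le C_\varepsilon M^{p-1}.
\]
The remainder is $W_0:=v_0-u_0=\sum_j\mathbb PP_jg_j^-\in L^2_\sigma$.

For $j\ge1$, the operator $e^{t\Delta}\mathbb PP_j$ has norm at most $Ce^{-c4^jt}$ on $L^p$ and on $L^\infty$. For $j=0$ it is bounded on $L^p$ and from $L^{2p}$ to $L^\infty$, and $\|g_0^-\|_{L^{2p}}\le C\varepsilon$. Since $1-\frac3p<\alpha$, summation gives
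\[
\|e^{t\Delta}W_0\|_{L^\infty}\le C\varepsilon t^{-\alpha/2},\qquad\|e^{t\Delta}W_0\|_{L^p}\le CMt^{-\alpha/2},\qquad0<t\le1.
\]
We have $\|e^{t\Delta}\mathbb P\nabla\cdot(a\otimes b)\|_{L^r}\le Ct^{-1/2}\|a\|_{L^\infty}\|b\|_{L^r}$ for $2\le r\le\infty$, and $\alpha<1$. For small $\varepsilon$, Picard iteration therefore gives a mild solution $W\in L^\infty(0,1;L^2)$ of \eqref{NSE} with data $W_0$, obeying the same two bounds.

In particular $W\in L^2_tL^\infty_x$ and $W\otimes W\in L^2_{x,t}$, so $W$ lies in the energy class and satisfies the energy equality. The classical weak-strong estimate \cite{Le,Serrin} for $u=v-W$ reads
\[
\|u(t)\|_{L^2}^2+\int_0^t\|\nabla u\|_{L^2}^2\le\|u_0\|_{L^2}^2+\int_0^t\|W\|_{L^\infty}^2\|u\|_{L^2}^2 .
\]
By Gronwall's lemma and interpolation, $\|u\|_{L^{10/3}(\R^3\times(0,1))}\le CM^{p-1}$. Finally, $\Psi(|v|)\le(2|u|)^{10/3}+(2|W|)^p$.
\end{proof}

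For $Z=(x,t)$ and $0<r<\sqrt t$, put
\[
\mathcal C(Z,r):=r^{-2}\iint_{Q(Z,r)}\big(|v|^3+|\pi|^{3/2}\big).
\]
We use the following form of the theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}; see \cite[Lemma 2.2]{ESS}.

\begin{proposition}\label{CKN}
There are universal constants $\varepsilon_0\in(0,1)$ and $c_k$ with the following property. If $\mathcal C(Z,r)<\varepsilon_0$, then for every $k\ge0$ the function $\nabla^kv$ is continuous on $\overline{Q(Z,r/2)}$ and is bounded there by $c_kr^{-k-1}$.
\end{proposition}

Let $\Reg$ be the set of $Z$ such that $\mathcal C(Z,r)<\varepsilon_0$ for some $r$. Since $\mathcal C$ is continuous in $Z$, this set is open, and each of its points is interior to a cylinder on which Proposition \ref{CKN} gives continuity. So $\Reg$ contains no singular point, and on $\Reg$ all $\nabla^kv$ and $\partial_t\nabla^k\omega$ are continuous and
\begin{equation}\label{vort}
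\partial_t\omega-\Delta\omega=\omega\cdot\nabla v-v\cdot\nabla\omega .
\end{equation}

Let $K$ be a large parameter. We call $Z$ \emph{quiet} if $Z\in\Reg$ and
\[
|v(Z)|+|\nabla v(Z)|+|\nabla^2v(Z)|<K^{-1}.
\]
Otherwise we call $Z$ \emph{active}. For large $K$ and $r\le1$,
\begin{equation}\label{active}
Z\text{ active}\quad\Longrightarrow\quad\mathcal C(Z,r)\ge(r^3/K)^{14}.
\end{equation}
To see this, suppose that $\mathcal C(Z,r)=\varepsilon<\varepsilon_0$ and rescale to the unit cylinder. The local energy inequality bounds the $L^2(B(1/2))$ norm of $v$ at the top time by $C\varepsilon^{1/3}$. Proposition \ref{CKN} and the interpolation inequality $\|v\|_{C^2}\le C\|v\|_{L^2}^{2/9}\|v\|_{C^3}^{7/9}$ then give, in the original variables, $|\nabla^kv(Z)|\le Cr^{-3}\varepsilon^{2/27}$ for $k\le2$. If $\varepsilon<(r^3/K)^{14}$, this is at most $CK^{-28/27}$, so $Z$ is quiet.

Until the end of Section \ref{sec4} we assume
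\begin{equation}\label{H}
\begin{gathered}
t_0,T\in[K^{-1},1],\qquad\tau:=\min\{t_0,T\},\qquad(x_0,t_0)\text{ is active},\\
\iint_S\Psi(|v|)\le K,\qquad\text{where }S:=\R^3\times(\tau/2,1).
\end{gathered}
\end{equation}
We use the parameters
\[
K_j:=K^{\gamma^j}\quad(j\ge1),\qquad\delta:=K_1^{-2}.
\]
First $\gamma$ is chosen large depending on $p$, and then $K\ge K_*(p)$ is taken large. The constants $C$ and $O(1)$ in the proofs do not depend on $\gamma$, so that $K_j^{O(1)}\le K_{j+1}$.

Split $v=U+V$, where $U=v1_{\{|v|>1\}}$. Since $U$ and $V$ vanish on complementary sets, $\pi=\pi_1+\pi_2$ with $\pi_1=\mathcal R_i\mathcal R_j(U_iU_j)$ and $\pi_2=\mathcal R_i\mathcal R_j(V_iV_j)$. By the Calder\'on-Zygmund inequality, the measure
\[
d\mu:=1_S\big(|U|^{10/3}+|\pi_1|^{5/3}+|V|^p+|\pi_2|^{p/2}\big)\,dxdt
\]
has mass at most $CK$. If $Q=Q(Z,r)\subset S$, H\"older's inequality gives
\begin{equation}\label{holder}
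\mathcal C(Z,r)\le Cr^{-\frac32}\mu(Q)^{\frac9{10}}+Cr^{3-\frac{15}p}\mu(Q)^{\frac3p}.
\end{equation}

\begin{lemma}\label{count}
A family of active points with times in $[\frac34\tau,1]$, whose spatial positions are at mutual distance at least $1$, has at most $K_1$ members.
\end{lemma}

\begin{proof}
Take $r=\frac12K^{-1/2}$. The cylinders of radius $r$ at these points are disjoint and lie in $S$. By \eqref{active} and \eqref{holder}, each has $\mu$-measure at least $K^{-O(1)}$.
\end{proof}

Fix a unit vector $e$, and let
\[
\mathcal H(z,s):=\{x:(x-z)\cdot e>K,\ |x-z|<K_7\}\times[s-\delta,T].
\]

\begin{proposition}[Half-ball of regularity]\label{halfball}
There are $z\in\R^3$ and $s_*\in[\frac34\tau+\delta,T]$ such that
\begin{enumerate}
\item[(a)] $(z,t')$ is active for some $t'\in[s_*,1]$;
\item[(b)] $(z-x_0)\cdot e\ge0$ and $|z-x_0|\le K_1K_7$;
\item[(c)] every point of $\mathcal H(z,s_*)$ is quiet.
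\end{enumerate}
\end{proposition}

\begin{proof}
Start with $(z_0,s_0)=(x_0,\tau)$, which satisfies (a) with $t'=t_0$. If $\mathcal H(z_i,s_i)$ contains an active point, call it $(z_{i+1},s_{i+1})$; it satisfies (a) with $t'=s_{i+1}$. Otherwise stop.

Each step increases $z_i\cdot e$ by more than $K$, moves $z_i$ by less than $K_7$, and decreases $s_i$ by at most $\delta$. As long as $i\le K_1$, we have
\[
s_i-\delta\ge\tau-(K_1+1)\delta\ge\tfrac34\tau.
\]
So Lemma \ref{count} applies to the active points above $z_0,\dots,z_i$, and gives $i+1\le K_1$. Hence the process stops at some $i<K_1$. The last pair has all the stated properties.
\end{proof}

Note that the bound on the number of steps does not involve $\delta$ or the radius $K_7$. This is what allowed us to choose them afterwards. From now on $z$, $s_*$ and $t'$ are fixed as in Proposition \ref{halfball}.

\section{Concentration and epochs of regularity}
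We show that $v$ concentrates near $z$ at earlier times. As in \cite{BP21}, the argument is by contraposition. In place of local-in-space smoothing we use a weighted energy estimate of the kind found in \cite{FL}. Put
\[
\beta=3-\tfrac3p,\qquad\varphi(x)=\big(1+K_2^{-2}|x-z|^2\big)^{-\beta/2},\qquad E(t)=\int\varphi|v(t)|^2dx .
\]

\begin{lemma}\label{conc}
For almost every $s\in(\tau/2,s_*-\delta/2)$ we have $E(s)\ge K_2^{-1}$.
\end{lemma}

\begin{proof}
We have $|\nabla\varphi|+|\Delta\varphi|\le CK_2^{-1}\varphi$. Since $0<\beta<3$, $\varphi$ is a Muckenhoupt $A_1$ weight, and by scaling its constant does not depend on $K_2$. Thus $\mathcal R_i\mathcal R_j$ is bounded on $L^r(\varphi\,dx)$ for $1<r<\infty$, uniformly in $K_2$ \cite[Chapter V]{St}. In particular,
\[
\int\varphi|\pi_2|^2\le C\int\varphi|V|^4\le CE,\qquad\int\varphi|\pi|^{3/2}\le C\int\varphi|v|^3 .
\]
By Young's inequality,
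\[
|v|^3+|\pi||v|\le C\big(|v|^2+|U|^{10/3}+|\pi_1|^{5/3}+|\pi_2|^2\big).
\]

Suppose that \eqref{LEI} holds from $s$ and that $E(s)<K_2^{-1}$. Then, for $s<t\le1$,
\[
E(t)\le K_2^{-1}+CK_2^{-1}\int_s^tE+CKK_2^{-1}.
\]
So $E\le CK/K_2$ on $[s,1]$. By H\"older's inequality,
\[
\int_s^1\!\!\int\varphi|v|^3\le\int_s^1E+\Big(\int_s^1E\Big)^{\frac14}\Big(\iint_S|U|^{10/3}\Big)^{\frac34}\le CKK_2^{-1/4}.
\]
Take $r=\sqrt{\delta/2}$. Since $Q((z,t'),r)\subset B(z,1)\times(s,1)$, we obtain
\[
\mathcal C((z,t'),r)\le C\delta^{-1}KK_2^{-1/4}.
\]
But \eqref{active} bounds the left side from below by $K_1^{-O(1)}$, a contradiction.
\end{proof}

\begin{proposition}[Epoch of regularity with vorticity concentration]\label{epoch}
There is a closed interval $I\subset[s_*-\frac34\delta,s_*-\frac12\delta]$ of length $K_2^{-2}$ such that $\R^3\times I\subset\Reg$ and
\begin{equation}\label{epochbound}
|\nabla^kv|\le c_kK_2^{k+1}\quad\text{on }\R^3\times I,\qquad k\ge0 .
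\end{equation}
Moreover, every interval $J\subset I$ with $|J|\ge K_3^{-3}$ satisfies
\begin{equation}\label{vortconc}
\int_J\int_{B(z,2K_4)}|\omega|^2\,dxdt\ge K_4^{-3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $r=K_2^{-1}$. By the pigeonhole principle, $[s_*-\frac34\delta,s_*-\frac12\delta]$ contains a closed interval $I'$ of length $2r^2$ with $\mu(\R^3\times I')\le CK\delta^{-1}r^2$. Let $I$ be its later half. For $Z\in\R^3\times I$, \eqref{holder} and $p\ge4$ give
\[
\mathcal C(Z,r)\le CK\delta^{-1}r^{3/10}<\varepsilon_0.
\]
Proposition \ref{CKN} yields \eqref{epochbound}. Together with \eqref{H}, this implies
\begin{equation}\label{Lp}
\int_I\|v(s)\|_{L^p}^2\,ds\le K_2^{O(1)} .
\end{equation}

Now let $\rho=K_4$, $\Gamma=(4\pi|x|)^{-1}$ and $\Gamma_\rho=\Gamma-\zeta_\rho*\Gamma$. By Newton's theorem, $\Gamma_\rho$ is supported in $\overline{B(\rho)}$ and $\|\nabla\Gamma_\rho\|_{L^1}\le C\rho$. Since $v$ is divergence free,
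\[
v-\zeta_\rho*v=-\Delta(\Gamma_\rho*v)=\nabla\times(\Gamma_\rho*\omega).
\]
Therefore
\[
\|v-\zeta_\rho*v\|_{L^2(B(z,\rho))}\le C\rho\|\omega\|_{L^2(B(z,2\rho))}.
\]
Next, $|\zeta_\rho*v|\le C\rho^{-3/p}\|v\|_{L^p}$ and $\varphi\le K_2^3|x-z|^{-\beta}$. With H\"older's inequality, these give
\[
\int_{B(z,\rho)}\varphi|\zeta_\rho*v|^2+\int_{|x-z|>\rho}\varphi|v|^2\le CK_2^3\rho^{-3/p}\|v\|_{L^p}^2 .
\]
Hence, for $s\in I$,
\[
E(s)\le CK_4^2\int_{B(z,2K_4)}|\omega(s)|^2+CK_2^3K_4^{-3/p}\|v(s)\|_{L^p}^2 .
\]
Integrate over $J$. By Lemma \ref{conc}, the left side contributes at least $K_3^{-4}$. By \eqref{Lp}, the last term contributes at most $\frac12K_3^{-4}$. This proves \eqref{vortconc}.
\end{proof}

\section{Carleman inequalities and quantitative backward uniqueness}\label{sec4}
Write $L=\partial_t-\Delta$. In this section $w$ is vector valued, and $\nabla^kw$ $(k\le2)$, $\partial_tw$ and $\partial_t\nabla w$ are continuous and bounded on its domain. Constants in Lemma \ref{carl} and Propositions \ref{BU}--\ref{UC} are universal. We start from a standard commutator computation; compare \cite{ESS} and \cite[Lemma 4.1]{Tao}.

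\begin{lemma}\label{carl}
Let $\phi$ be smooth on $\R^3\times[0,T_1]$, with $\nabla^2\phi=-2\kappa(t)\,\mathrm{Id}$ and $\kappa>0$. Put
\[
F=\partial_t\phi+|\nabla\phi|^2,\qquad G=\partial_tF+2\nabla\phi\cdot\nabla F,\qquad\nu=8\kappa+1,
\]
and let $m(t)>0$ solve $m'=-\nu m$. Let $w$ be defined on $\R^3\times[0,T_1]$, and suppose that
\begin{equation}\label{pos}
G-\nu F\ge1+|\nabla\phi|^2\quad\text{on the support of }w.
\end{equation}
With $u=e^\phi w$ and $H(t)=\int(|\nabla u|^2-F|u|^2)\,dx$, we have
\begin{multline}\label{carleman}
\frac12\iint me^{2\phi}\big(|w|^2+|\nabla w|^2\big)\le\iint me^{2\phi}|Lw|^2\\+m(0)H(0)+m(T_1)\int F|u|^2\,dx\,\Big|_{t=T_1}.
\end{multline}
\end{lemma}

\begin{proof}
We have $e^\phi Lw=\mathcal Su+\mathcal Au$, where
\[
\mathcal Su=-\Delta u-Fu,\qquad\mathcal Au=\partial_tu+2\nabla\phi\cdot\nabla u+(\Delta\phi)u.
\]
The function $\Delta\phi$ does not depend on $x$, and $e^\phi$ has Gaussian decay. Integration by parts gives
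\[
2\int\mathcal Su\cdot\mathcal Au\,dx=H'+\int\big(-8\kappa|\nabla u|^2+G|u|^2\big)dx .
\]
Since $mH'=(mH)'+\nu mH$, it follows that
\[
m\int e^{2\phi}|Lw|^2\ge(mH)'+m\int\big(|\nabla u|^2+(G-\nu F)|u|^2\big).
\]
Integrate in time. Then use \eqref{pos} and $e^{2\phi}|\nabla w|^2\le2|\nabla u|^2+2|\nabla\phi|^2|u|^2$.
\end{proof}

The next two propositions concern functions that satisfy
\begin{equation}\label{ineq}
|Lw|\le\tfrac14\big(|w|+|\nabla w|\big),\qquad|w|+|\nabla w|\le1 .
\end{equation}
The first is a local, quantitative version of the backward uniqueness theorem in a half-space from \cite{ESS}. Its weight is a Gaussian with a moving center. Weights with moving centers were used for other purposes in \cite{EKPV}.

\begin{proposition}[Backward uniqueness in a tangent ball]\label{BU}
Let $0<t_1<T_1\le1$ and $A\ge1/t_1$, and put $D=B(e^{20}Ae_1,e^{20}A)$. If \eqref{ineq} holds on $D\times[0,T_1]$, then
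\[
\int_{t_1}^{T_1}\!\int_{B(2e_1,1)}|w|^2\,dxdt\le CA^7e^{-At_1}+e^{CA^2}\int_D|w(x,T_1)|^2dx .
\]
\end{proposition}

\begin{proof}
Put
\[
\theta(t)=A(e^{20t}-1),\qquad\xi=x-\theta e_1,\qquad\phi=2\theta x_1-|x|^2=\theta^2-|\xi|^2 .
\]
Here $\kappa=1$ and $\nu=9$, and we take $m=e^{-9t}$. Direct computation gives $\nabla\phi=-2\xi$ and
\[
F=2\theta'x_1+4|\xi|^2,\qquad G=(2\theta''-16\theta')x_1+16\theta\theta'-32|\xi|^2 .
\]
Thus
\[
G-9F-|\nabla\phi|^2=(2\theta''-34\theta')x_1+16\theta\theta'-72|\xi|^2 .
\]
On $\{\phi\ge1\}$ we have $x_1>0$, $|\xi|\le\theta$ and $\theta\ge1$. Since $\theta''=20\theta'$ and $\theta'\ge20\theta$, the last expression is at least $248\theta^2\ge1$ there.

Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. The set $\{\phi\ge1\}$ is a compact subset of $D\times(0,T_1]$. So Lemma \ref{carl} applies to $\tilde w=\chi(\phi)w$, and $H(0)=0$.

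On $\{\phi\ge2\}$ we have $|L\tilde w|^2\le\frac18(|\tilde w|^2+|\nabla\tilde w|^2)$, which is absorbed by the left side of \eqref{carleman}. The set $\{1<\phi<2\}$ has measure at most $CA^3$, and on it $e^{2\phi}\le e^4$ and $|L\tilde w|\le CA^2$. Also $F,\phi\le CA^2$ on $D\times[0,T_1]$. Therefore
\[
\iint_{\{\phi\ge2\}}e^{2\phi}|w|^2\le CA^7+e^{CA^2}\int_D|w(x,T_1)|^2dx .
\]
On $B(2e_1,1)\times[t_1,T_1]$ we have $\phi\ge40At_1-9\ge31At_1$, and the claim follows.
\end{proof}

The second proposition is a variant of \cite[Proposition 4.3]{Tao}.

\begin{proposition}[Unique continuation]\label{UC}
Suppose that \eqref{ineq} holds on $\R^3\times[0,1]$. If $\rho$ exceeds a universal constant, then
\[
\int_{1/2}^{3/4}\!\int_{B(\rho)}|w|^2\,dxdt\le Ce^{-\rho^2}+e^{\rho^3}\int_{B(1)}|w(x,1)|^2dx .
\]
\end{proposition}

\begin{proof}
Put $A=4\rho^2$, $d=\rho^{-3}$, $\sigma(t)=1+d-t$ and
\[
\phi=\psi(t)-\frac{|x|^2}{8\sigma},\qquad\text{where }\psi(0)=0,\quad\psi'=\frac{Ae^{2t}}\sigma .
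\]
Now $\nu=1+1/\sigma$, and we take $m=\sigma e^{-t}$. We compute
\[
|\nabla\phi|^2=\frac{|x|^2}{16\sigma^2},\qquad F=\psi'-\frac{|x|^2}{16\sigma^2},\qquad G=\psi''-\frac{|x|^2}{16\sigma^3}.
\]
Since $\psi''=(2+1/\sigma)\psi'$, we get $G-\nu F=\psi'+|\nabla\phi|^2$. So \eqref{pos} holds.

Apply Lemma \ref{carl} and absorb the term containing $Lw$. At $t=0$ we have $m(0)H(0)\le C$. At $t=1$ we have $mF\le eA$ and $\psi(1)\le8A\log(2/d)$. On $B(\rho)\times[\frac12,\frac34]$ we have $m\ge c$ and $\phi\ge A/4-\rho^2/2=\rho^2/2$. Hence
\[
e^{\rho^2}\int_{1/2}^{3/4}\!\int_{B(\rho)}|w|^2\le C+CA(2/d)^{16A}\int_{\R^3}e^{-|x|^2/(4d)}|w(x,1)|^2dx .
\]
The coefficient of the last integral is $\exp(O(\rho^2\log\rho))$. The part of that integral over $\{|x|>1\}$ is at most $Ce^{-\rho^3/8}$. The claim follows for large $\rho$.
\end{proof}

We can now transfer the concentration to time $T$.

\begin{proposition}\label{core}
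Assume \eqref{H}, with $K\ge K_*(p)$. Then there is $y\in\R^3$ such that
\[
K+1\le|y-x_0|\le K_8,\qquad|\omega(y,T)|\ge e^{-K_7},
\]
and every point of $B(y,1)\times\{T\}$ is quiet.
\end{proposition}

\begin{proof}
We may take $e=e_1$. Let $I$ be as in Proposition \ref{epoch}, and put $y_0=z+(K+3)e_1$.

\emph{Step 1: unique continuation.} Let $\lambda=K_3^{-1}$. For $t_*$ in the later half of $I$, set
\[
w(x,t)=\lambda^2\omega\big(y_0+\lambda x,\ t_*+\lambda^2(t-1)\big),\qquad(x,t)\in\R^3\times[0,1].
\]
By \eqref{vort} and \eqref{epochbound}, $w$ satisfies \eqref{ineq}. Take $\rho=K_4^2$, so that $B(z,2K_4)\subset B(y_0,\lambda\rho)$. By \eqref{vortconc} with $J=[t_*-\frac12\lambda^2,t_*-\frac14\lambda^2]$,
\[
\int_{1/2}^{3/4}\!\int_{B(\rho)}|w|^2\ge\lambda^{-1}K_4^{-3}\ge K_4^{-3}.
\]
Proposition \ref{UC} then gives
\[
\int_{B(y_0,1)}|\omega(x,t_*)|^2dx\ge\lambda^{-1}\int_{B(1)}|w(x,1)|^2dx\ge\tfrac12K_4^{-3}e^{-K_4^6}.
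\]
Integrating in $t_*$, we obtain
\begin{equation}\label{step1}
\int_I\int_{B(y_0,1)}|\omega|^2\,dxdt\ge e^{-K_5}.
\end{equation}

\emph{Step 2: backward uniqueness.} Let $A=K_6$, $t_1=\delta/4$ and $T_1=T-s_*+\delta$. Let $D$ be as in Proposition \ref{BU}, and put
\[
D'=z+(K+1)e_1+D,\qquad w(x,t)=\omega\big(z+(K+1)e_1+x,\ s_*-\delta+t\big).
\]
The open unit neighborhood of $D'$, multiplied by $[s_*-\delta,T]$, lies in $\mathcal H(z,s_*)$. It therefore consists of quiet points, and by \eqref{vort} the function $w$ satisfies \eqref{ineq} on $D\times[0,T_1]$.

Since $I\subset[s_*-\delta+t_1,T]$, Proposition \ref{BU} and \eqref{step1} give
\[
e^{-K_5}\le CK_6^7e^{-K_6\delta/4}+e^{CK_6^2}\int_{D'}|\omega(x,T)|^2dx .
\]
The first term on the right is at most $\frac12e^{-K_5}$, and $|D'|\le CK_6^3$. Hence $|\omega(y,T)|\ge e^{-K_7}$ for some $y\in D'$. The bounds on $|y-x_0|$ follow from Proposition \ref{halfball}(b).
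\end{proof}

\section{Proof of Theorems \ref{thm1}--\ref{thm2}}
\subsection{Proof of Theorem \ref{thm1}}
Let $\ell^2=\max\{T,T^*\}$ and consider $\ell v(\ell x,\ell^2t)$. Its initial data satisfy $N_\infty(\,\cdot\,;1)\le CM$. The times $T$ and $T^*$ become numbers in $[\Lambda^{-1},1]$.

Put $K=\Lambda^{C_1}$, with $C_1=C_1(p)$ large. Then $K\ge K_*$. The image of $(x_0,T^*)$ is active, whether it is singular or satisfies \eqref{alt}. By Lemma \ref{apriori}, all of \eqref{H} holds, so Proposition \ref{core} applies.

Put $h=\frac12e^{-K_7}$, so that $h\ge e^{-\Lambda^C}$. In the original variables, we obtain a point $y$ with
\[
(K+1)\ell\le|y-x_0|\le K_8\ell,\qquad|\omega(y,T)|\ge2h\ell^{-2},
\]
and $|\nabla\omega(\cdot,T)|\le\ell^{-3}$ on $B(y,\ell)$. Consequently
\begin{equation}\label{moll}
|(\zeta_{h\ell}*\omega)(y,T)|\ge h\ell^{-2}.
\end{equation}
After an integration by parts, the left side is at most $C(h\ell)^{-4}\int_{B(y,\ell)}|v(x,T)|\,dx$. Hence
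\[
\int_{B(y,\ell)}|v(x,T)|\,dx\ge ch^5\ell^2 .
\]
Since $\sqrt T\le\ell\le\Lambda\sqrt T$, this gives \eqref{main}. \qed

\subsection{Proof of Theorem \ref{thm2}}
We use Theorem \ref{thm1} with $p=4$.

(i) By \cite{Le}, $cM^{-4}\le T^*\le CM^4$. Also $\|v_0\|_{L^3}\le CM$. Apply Theorem \ref{thm1} with a large power of $M$ in place of $M$. For $T\in[M^{-5},M^5]$ we then have $\Lambda\le M^C$ and $\Lambda\sqrt T\ge M$, which proves (i).

(ii) Rescale so that $T^*=1$. Theorem \ref{thm1} and the Cauchy-Schwarz inequality give
\begin{equation}\label{crude}
\|v(T)\|_{L^2}\ge\exp\big(-(MT)^C\big),\qquad T\ge1 .
\end{equation}
This proves (ii) for $T\le T_1:=C_2M^4$, where $C_2$ is a large universal constant.

By the energy inequality, there is $s\in(0,T_1/2)$ from which \eqref{LEI} holds with $\varphi=1$, and such that $\|v(s)\|_{L^2}\|\nabla v(s)\|_{L^2}\le C_2^{-1/2}$. By Leray's small data theory and weak-strong uniqueness, $v$ is a strong solution after time $s$, and $\int_s^\infty\|\Delta v\|_{L^2}^2\le\|\nabla v(s)\|_{L^2}^2$. Agmon's inequality gives
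\[
\int_s^\infty\|v\|_{L^\infty}^2\le C\int_s^\infty\|\nabla v\|_{L^2}\|\Delta v\|_{L^2}\le C\|v(s)\|_{L^2}\|\nabla v(s)\|_{L^2}\le1 .
\]

For $t\ge T_1/2$ we use the Dirichlet quotient $\mathcal D=\|\nabla v\|_{L^2}^2/\|v\|_{L^2}^2$, as in \cite{BT}. It is well defined by \eqref{crude}, and $\frac d{dt}\log\|v\|_{L^2}=-\mathcal D$. With $Y=-\Delta v-\mathcal Dv$,
\[
\tfrac12\mathcal D'=\frac{-\|Y\|_{L^2}^2-\langle v\cdot\nabla v,Y\rangle}{\|v\|_{L^2}^2}\le\tfrac14\|v\|_{L^\infty}^2\mathcal D .
\]
By \eqref{crude} at time $T_1$, we have $\int_{T_1/2}^{T_1}\mathcal D\le M^C$. So $\mathcal D\le M^C$ at some time in $[T_1/2,T_1]$, and Gronwall's lemma gives $\mathcal D\le2M^C$ on $[T_1,\infty)$. Thus
\[
\|v(T)\|_{L^2}\ge\|v(T_1)\|_{L^2}\,e^{-2M^CT}\qquad(T\ge T_1).
\]
Together with \eqref{crude} and $\|v_0\|_{L^2}\le M$, this proves (ii). \qed

\subsection{Optimality of the dependence on time}
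The following is a standard stable manifold construction; compare \cite{FS}.

\begin{proposition}\label{sharp}
There is a nonzero solution $v\in C([0,\infty);H^2)$ of \eqref{NSE} with $\|v(t)\|_{L^2}\le e^{-t}$ for all $t\ge0$.
\end{proposition}

\begin{proof}
Let $P_-$ be the Fourier projection onto $\{|\xi|^2\le\frac32\}$ and let $P_+=\mathrm{Id}-P_-$. Take a small, nonzero, divergence free $a=P_+a\in H^2$. With $B=-\mathbb P\nabla\cdot(v\otimes v)$, consider
\[
v(t)=e^{t\Delta}a+\int_0^te^{(t-s)\Delta}P_+B(s)\,ds-\int_t^\infty e^{(t-s)\Delta}P_-B(s)\,ds .
\]
For $t>0$, the operators $e^{t\Delta}P_+\mathbb P\nabla\cdot$ and $e^{-t\Delta}P_-\mathbb P\nabla\cdot$ have norms on $H^2$ at most $Ct^{-1/2}e^{-t}$ and $Ce^{3t/2}$ respectively. Since $H^2$ is an algebra, both integrals define bounded quadratic maps for the norm $\sup_te^t\|v(t)\|_{H^2}$. The contraction principle gives a small fixed point. It solves \eqref{NSE}, and $P_+v(0)=a\ne0$.
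\end{proof}

This solution satisfies \eqref{alt} and $\|v_0\|_{L^2}\le M(T^*)^{1/4}$ for some $x_0$, $T^*$ and $M$.

\section{Critical norms and blow-up from the right (Theorems \ref{thm3}--\ref{thm4})}\label{sec6}
Both theorems follow by adding the lower bounds \eqref{moll} over many scales, in the spirit of \cite{Tao}.

\begin{proposition}\label{stack}
Let $1\le q<\infty$ and let $v$ be smooth on $(0,T^*)$. Let $0<t_1<\dots<t_n<T^*$ and $\ell_k=\sqrt{T^*-t_k}$. Suppose that
\[
\ell_{k+1}\le\tfrac12\ell_k\quad(k<n),\qquad N_\infty(v(t_k);\ell_k)\le M\quad(k\le n).
\]
Suppose also that either $(x_0,T^*)$ is singular, or $v(\cdot,T^*)$ is continuous at $x_0$ with $|v(x_0,T^*)|\ge1/\ell_n$. Then
\[
N_q(v(T);\ell_n)\ge n^{1/q}e^{-M^C}\qquad\text{whenever }|T-T^*|\le\tfrac12\ell_n^2 .
\]
\end{proposition}

\begin{proof}
Put $a_j(u)=2^{-j}\|\dot\Delta_ju\|_{L^\infty}$ and $\eta(s)=\min\{s^2,s^{-1}\}$. Apply the proof of Theorem \ref{thm1} to $v(\cdot,t_k+\cdot)$ at time $T-t_k$. Here $\Lambda\le2M$, so \eqref{moll} holds for some $y$, some $\ell\in[\ell_k,2\ell_k]$ and some $h\in[e^{-M^C},1]$.

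By Bernstein's inequalities,
\[
\|\zeta_{h\ell}*\nabla\times\dot\Delta_ju\|_{L^\infty}\le C4^j\min\{1,(2^jh\ell)^{-3}\}\,a_j(u)\le Ch^{-3}\ell^{-2}\eta(2^j\ell_k)\,a_j(u).
\]
Summing in $j$ and using \eqref{moll}, we find $\sum_j\eta(2^j\ell_k)a_j(v(T))\ge ch^4\ge e^{-M^C}$. Now sum in $k$. With $b_j=\sum_k\eta(2^j\ell_k)$, this gives
\begin{equation}\label{sum}
ne^{-M^C}\le\sum_jb_j\,a_j(v(T)).
\end{equation}
The geometric separation of the $\ell_k$ implies
\[
\sup_jb_j\le C,\qquad\sum_jb_j\le Cn,\qquad\sum_j2^{j/2}b_j\le C\sum_k\ell_k^{-1/2}\le C\ell_n^{-1/2}.
\]
Let $v(T)=f+g$. Bernstein's inequalities give $a_j(f)\le C2^{j/2}\|f\|_{L^2}$, and they bound the $\ell^q$ norm of $(a_j(g))_j$ by $C\|g\|_{\dot B^{-1+3/p}_{p,q}}$. By H\"older's inequality, the right side of \eqref{sum} is at most
\[
C\ell_n^{-1/2}\|f\|_{L^2}+Cn^{1-1/q}\|g\|_{\dot B^{-1+3/p}_{p,q}} .
\]
Take the infimum over $f$ and $g$.
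\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Since $L^3\subset\dot B^{-1/4}_{4,3}$, it is enough to treat the Besov spaces.

(i) Suppose that $|v(x_0,T)|\ge2^nT^{-1/2}$ for some $x_0$ and some $n\ge1$. Apply Proposition \ref{stack} with $T^*=T$ and $t_k=(1-4^{-k})T$. It gives $M\ge n^{1/q}e^{-M^C}$, so $n\le\exp(M^C)$ after enlarging $C$. This proves (i).

(ii) Suppose that $3(n+1)$ of the intervals $I_j$ contain such a time, where $n\ge1$. Select $n+1$ of them whose indices differ by at least $3$, and let $t_1<\dots<t_{n+1}$ be the corresponding times. Then $\ell_{k+1}\le\frac12\ell_k$ for $k\le n$. Proposition \ref{stack} with $T=t_{n+1}$ gives
\[
n^{1/q}e^{-M^C}\le N_q(v(t_{n+1});\ell_n)\le N_q(v(t_{n+1});\ell_{n+1})\le M .
\]
This proves the bound on the number of intervals.

Now take $J$ large and $M=(\frac12\log J)^{1/C}$. At most $\sqrt J$ intervals are exceptional. On $I_j$ with $J/2\le j<J$, we have $\log\log\frac1{T^*-t}=\log J+O_{T^*}(1)$. So for every $c<1/C$,
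\begin{equation}\label{Nrate}
\limsup_{t\uparrow T^*}\frac{N_q(v(t);\sqrt{T^*-t})}{(\log\log\frac1{T^*-t})^c}=\infty ,
\end{equation}
and \eqref{rate} follows.

(iii) Choose $c_*\in(0,1]$ so that \eqref{Nrate} holds with $c=c_*$, $p=4$ and $q=3$. Put $\Theta(s)=(\log\log(e^e+s))^{c_*}$. This function is increasing and concave, so $\Theta(s)/s$ is decreasing.

Suppose that $\int|v|^3/\Theta(|v|)\,dx\le A$ for all $t$ near $T^*$. With $\lambda=(T^*-t)^{-1/2}$, split $v(t)=f+g$, where $f=v(t)1_{\{|v(t)|>\lambda\}}$. Then
\[
\lambda\|f\|_{L^2}^2\le A\Theta(\lambda),\qquad\|g\|_{L^3}^3\le A\Theta(\lambda).
\]
Hence $N_3(v(t);\sqrt{T^*-t})\le C(1+A\Theta(\lambda))^{1/2}$, which contradicts \eqref{Nrate}. \qed

\subsection{Proof of Theorem \ref{thm4}}
Restart $v$ at time $T^*-2|s|$, and apply Theorem \ref{thm1} at the time corresponding to $T^*+s$. Then $\Lambda\le2M$. H\"older's inequality on the annulus in \eqref{main} gives the first bound.

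For the second, put $t_k=(1-4^{-k})T^*$, and let $n$ be the largest integer with $|s|\le\frac124^{-n}T^*$. Then $n\ge1$ and $n\ge c\log(T^*/|s|)$. Apply Proposition \ref{stack} with $q=3$ and $T=T^*+s$, and use $N_3(u;\ell)\le C\|u\|_{L^3}$. \qed

\end{document}
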